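\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{fact}{Fact}
\newenvironment{proof}{\par\noindent{\it Proof.}\ }{\hfill$\Box$\par\medskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}
\title{The Domino Problem of the Hyperbolic Plane Is Undecidable for a Single Convex Tile}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that no algorithm decides whether a given convex polygon tiles the hyperbolic plane. No matching rule is imposed, and the number of sides can be fixed in advance. The tilings by our polygons have no symmetry other than the identity, so that we also obtain a strongly aperiodic convex monotile. Undecidability for finite sets of tiles of unbounded size was proved by Margenstern and by Kari in~2007.
\end{abstract}

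\section{Introduction}

Wang \cite{wang} asked for an algorithm deciding whether a finite set of tiles can tile the Euclidean plane, and Berger \cite{berger} showed that there is none. Robinson \cite{rob71} asked the same question for the hyperbolic plane, and later settled the variant in which one tile is prescribed \cite{rob78}. His question was answered in 2007 by Margenstern \cite{marg}, with coloured regular heptagons, and independently by Kari \cite{kari07}. The result has since been extended to surface groups \cite{abm} and to all hyperbolic groups which are not virtually free \cite{bartholdi}. In these theorems the number of tiles grows with the simulated machine, as it must when the underlying shape is fixed.

If the shapes may vary, one can ask how few tiles are enough. In the Euclidean plane, the number went down from five \cite{ollinger} to three \cite{dl3} and then to two \cite{stade}. One tile is enough with additional matching rules \cite{stade}, or in dimension three \cite{dl1}. For convex Euclidean tiles, undecidability is known with an unbounded number of tiles \cite{dzuk}. In the hyperbolic plane, Margulis and Mozes \cite{mm} found convex polygons which tile, but never with a cocompact symmetry group. Tarasov \cite{tarasov} found single tiles with arbitrarily large Heesch numbers, and Maiti \cite{maiti} recently found convex ones, with a growing number of sides. As far as we know, the decision problem for one hyperbolic tile, which belongs to the circle of questions in \cite{gssurvey}, has remained open.

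In the second section, we explain the plan and state the two results on Wang tiles which we use. In the third section, we organize a tiling into rows. The fourth section builds a transducer, and the fifth one makes it run along the rows by means of local rules. In the sixth section, we turn these rules into the angles and sides of one polygon. In the seventh section, we finish the proof of the following theorem.

\begin{thm}\label{main}
There are an integer $n$ and an algorithm which, given a Turing machine $M$, produces a convex $n$-gon $P$ of the hyperbolic plane with the following properties.
\begin{itemize}
\item[(i)] $P$ tiles the plane if and only if $M$ does not halt on the empty tape.
\item[(ii)] Every tiling by $P$ is edge-to-edge, has all its tiles of the same handedness, and has no symmetry other than the identity.
\end{itemize}
The angles of $P$ are rational multiples of $\pi$, and its vertices have algebraic coordinates.
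\end{thm}

Hence the tiling problem of the hyperbolic plane is undecidable for one convex tile, whether or not reflections are allowed. The eighth section draws some corollaries, and the last one says what remains open.

Several ingredients come from earlier work. Reading a hyperbolic tiling row by row goes back to \cite{rob78} and is developed in \cite{gsrps,kari07}. Signals with a left and a right version are used in \cite{marg}. Selecting a Wang tile by rotating a polygon with many sides is the idea of the wheel of \cite{dl3}. Arithmetic conditions on the angles are used to control the vertices of convex tilings in \cite{maiti,dzuk}. The simulation by blocks in section~\ref{transducers} is a standard technique, see \cite{drs}.

\section{The general strategy}

A {\bf tiling} by a polygon $P$ is a family of isometric copies of $P$ which cover the plane and have disjoint interiors. Polygons are given by the coordinates of their vertices in the hyperboloid model. We number the Turing machines $M_1,M_2,\dots$, and start all of them on the empty tape.

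We shall write a long cyclic word around $P$, one letter at each corner. When a new tile is laid against a row of older ones, we can turn it so as to choose the letters at four consecutive corners. All its other letters are then imposed on us. So we need a code which works although one corner at each vertex carries an arbitrary letter. The code will be checked by the condition that the angles at a vertex add up to $2\pi$.

The length of the word depends on the rules to be encoded, so the rules must work for tiles with any large number of sides. To keep that number fixed, the rules must not depend on the machine either. The machine will enter only through the degree $k$ of certain vertices.

The undecidability comes from the Euclidean plane. A {\bf diagram} of a partial map $f\colon S\times S\to S$ is a map $y\colon\Z^2\to S$ such that
\[
y(t+1,i)=f\bigl(y(t,i-1),y(t,i)\bigr)\qquad\text{for all }t,i.
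\]
Consider a set of Wang tiles in which a tile is determined by its west and south colours. Let $f(a,b)$ be the tile which fits east of $a$ and north of $b$, if there is one. Then the diagrams of $f$ are the tilings, read along the diagonals. In this language, the undecidability of the deterministic tiling problem and the existence of a four-way deterministic aperiodic tile set give the following statements.

\begin{fact}[Kari \cite{kari92}]\label{kari}
From $e$ one can compute a finite set $S_e$ and a partial map $f_e\colon S_e\times S_e\to S_e$ which has a diagram if and only if $M_e$ does not halt.
\end{fact}

\begin{fact}[Kari and Papasoglu \cite{kp}]\label{kpfact}
There are a finite set $S_*$ and a partial map $f_*\colon S_*\times S_*\to S_*$ such that $f_*$ has a diagram, no diagram of $f_*$ is invariant under a non-zero translation, and $b$ is determined by $f_*(a,b)$ and $f_*(b,c)$ whenever both are defined.
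\end{fact}

Fact~\ref{kpfact} is needed only for the statement on symmetries.

\section{The general frame: layered maps}

Throughout, $N\ge4$, $m$ is a positive multiple of $5$, and $k=2m+3$. So $k\ge13$ is prime to $10$. A {\bf map} is a decomposition of the oriented topological plane into $2N$-gons, meeting edge-to-edge, in which the vertices of each face are alternately {\bf small}, of degree $5$, and {\bf large}, of degree $k$.

\subsection{Rows}

Suppose that each edge of a map is declared either horizontal and directed rightwards, or vertical and directed downwards, subject to the following rule.
\begin{itemize}
\item[(L1)] Going counterclockwise around a vertex, we meet one incoming horizontal edge, the {\bf left edge}; some outgoing vertical edges, the {\bf spokes}; one outgoing horizontal edge, the {\bf right edge}; and at most one incoming vertical edge, the {\bf stem}.
\end{itemize}
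Every vertex then has at least two spokes. They are met from left to right, and the leftmost one is the {\bf first spoke}. The one or two corners met between the right edge and the left edge are the {\bf upper} corners of the vertex. The others are its {\bf lower} corners.

Walk counterclockwise around a face. By (L1), either we only follow horizontal edges rightwards, or the walk splits into {\bf rounds}. A round consists of a vertical edge followed downwards, a non-empty horizontal path followed rightwards, a vertical edge followed upwards, and at most one horizontal edge followed leftwards. We call the rightward path a {\bf floor}. Its two ends have a stem, and its inner vertices have none. The map is {\bf layered} if, in addition:
\begin{itemize}
\item[(L2)] The boundary of each face consists of exactly one round.
\end{itemize}
A floor then has $2N-2$ or $2N-3$ edges, so it has both small and large inner vertices.

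\begin{lem}\label{rows}
Layered maps exist. In each of them, the horizontal edges form bi-infinite paths $H_\ell$, $\ell\in\Z$, called {\bf rows}, and each vertical edge goes from some $H_\ell$ to $H_{\ell+1}$. An automorphism which preserves the orientation, the layering and each row is the identity.
\end{lem}

\begin{proof}
Start from a bi-infinite path of alternately small and large vertices without stems. Give each vertex as many spokes as its degree requires. Join the lower ends of two consecutive spokes by a path of $2N-2$ edges if they have the same upper end, and of $2N-3$ edges otherwise. These paths form a new row on which small and large vertices alternate. Repeating this, we get a layered half-plane. The degrees are bounded, so a diagonal argument around deeper and deeper vertices gives a layered map.

Now take any layered map. By (L2) and simple connectivity, there is an integer function on the vertices which is constant along horizontal edges and grows by one along vertical edges. By (L1), the horizontal edges form disjoint lines or cycles. If $H$ is one of them, the faces just below $H$ follow one another, separated by the spokes of $H$, and their floors make up another one, $H'$. Every horizontal edge lies on a floor, so each line or cycle is $H'$ for exactly one $H$. If $H'$ is a cycle, then $H$ is a cycle with at most half as many vertices. This cannot go on upwards forever, so there is no cycle. The strips between successive lines then fill the plane.

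An automorphism as in the statement shifts $H_\ell$ by some number $s_\ell$ of steps. Counting spokes gives $|s_{\ell+1}|\ge2|s_\ell|$. Hence it fixes some row pointwise, and so it is the identity.
\end{proof}

\subsection{Marks}

Condition (L2) concerns a whole face. We can check it at the vertices if each face has exactly one {\bf marked} corner, at a small vertex. Put a {\bf bit} on each horizontal edge, with this rule.
\begin{itemize}
\item[(B)] At a vertex with a stem, the bits of the left and right edges are $1$ and $0$, respectively. At a vertex without a stem, they are $0$ and $1$ if the upper corner is marked, and they are equal otherwise.
\end{itemize}

\begin{lem}\label{marks}
If each face has exactly one marked corner, then (L1) and (B) imply (L2).
\end{lem}

\begin{proof}
The bits of a floor begin with $0$ and end with $1$, so each floor of a face passes through the marked corner of that face. Hence there is at most one round. If there were none, the bit would change exactly once around the face, which is impossible.
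\end{proof}

Conversely, suppose that the marked corner of a face of a layered map is at an inner vertex of its floor. Then (B) is satisfied by putting $0$ on the floor before the mark and $1$ after it.

\section{A parenthesis on transducers}\label{transducers}

A {\bf transducer} is a partial map $\delta\colon Q\times A\to Q\times A$, where $Q$ and $A$ are finite. Started in a state $q$, it defines a partial map $T_q$ on finite words and on $A^\N$. For $x,y\in A^\Z$, we say that $y$ is an {\bf image} of $x$ if there are states $q_\ell$ with $\delta(q_\ell,x_\ell)=(q_{\ell+1},y_\ell)$ for all $\ell$. An {\bf orbit} is a family $(x^j)_{j\in\Z}$ in which each $x^j$ is an image of $x^{j+1}$. A binary sequence is an {\bf $m$-beat} if any $m$ consecutive terms contain exactly one~$1$.

\begin{lem}\label{machine}
There are a transducer $W$ over an alphabet $A=\{0,1\}\times A'\times S_*$ and a computable function $e\mapsto m(e)$, whose values are multiples of $5$, such that:
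\begin{itemize}
\item[(a)] $W$ copies the first track. When it reads $a$ and then $b$ on the third track, it writes $f_*(a,b)$ there at the second of these steps.
\item[(b)] If $W$ has an orbit whose first track is an $m(e)$-beat, then $M_e$ does not halt.
\item[(c)] If $M_e$ does not halt, there are words $z^j\in(A'\times S_*)^\Z$ such that $(u,z^j)_{j\in\Z}$ is an orbit for every $m(e)$-beat $u$.
\end{itemize}
\end{lem}

\begin{proof}
We first describe a cellular automaton $U$ of radius one. A cell holds a boundary bit, a data bit, an output which is blank or a bit, and two work areas. The boundary bits never change, and their $1$'s indicate the first cells of the {\bf blocks}.

Suppose that all blocks have length $m$. Each block owns a copy of one fixed Turing machine. This machine moves on its own block, where it uses the first work area, and on the preceding block, where it uses the second one. So different copies do not interfere. The machine measures $m$, finds the exponent $e$ of $2$ in $m$, and computes $S_e$ and $f_e$. It reads the data bits of the preceding block and of its own block as the binary numbers of two elements $a,b$ of $S_e$. If this is possible and $f_e(a,b)$ is defined, it writes the number of $f_e(a,b)$ on the outputs of its block. In all cases it then stops. The automaton $U$ performs one step of all the machines, and is defined arbitrarily on ill-formed neighbourhoods.

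For fixed $e$ and large $m$, the machine has enough room and stops in time polynomial in $m$. So, by simulation, we can compute $m=m(e)$ of the form $2^e5^t$, $t\ge1$, such that $|S_e|\le2^m$ and such that, whatever the data, the machine has enough room and stops in fewer than $2^m$ steps.

The {\bf reset} is a partial map on cells. It is undefined if the output is blank. Otherwise it moves the output to the data bit, clears the output and the work areas, and puts a machine in its initial state if the boundary bit is $1$.

A letter of $A'$ is a cell of $U$ together with a counter bit. A run of $W$ keeps a constant {\bf flag}, $0$ or $1$, in its state, and does the following.
\begin{enumerate}
\item It copies the first track. It checks that from each $1$ of this track, included, to the next one, excluded, exactly one boundary bit is $1$.
\item In each block, it adds one to the binary number written by the counter bits, least significant digit first. It discards the carry out of the block, after checking that this carry equals the flag.
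\item It applies $U$ if the flag is $0$, and the reset if the flag is $1$.
\item It moves the resulting second track forward by one position.
\item It acts on the third track as in (a).
\end{enumerate}
Thanks to step 4, the letter written at position $\ell$ depends only on the letters read at $\ell-2,\ell-1,\ell$, on the flag and on a carry. The checks need only a finite memory. So this is a transducer, whose transition is undefined when a check or a partial map fails.

Consider an orbit whose first track is an $m$-beat, with $m=m(e)$. By step 4, all shifts of the sequence of boundary bits occur in the orbit. They all pass check 1 against the same beat, so all blocks have length $m$. Undo the shifts. By step 2, the flag is $1$ exactly once in every $2^m$ steps. After a reset the machines start afresh, and after $2^m-1$ applications of $U$ the next reset must be defined. So the data found after the successive resets form a diagram of $f_e$. With fact~\ref{kari}, this proves (b).

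Conversely, a diagram of $f_e$ gives a second track which evolves in this way, and a diagram of $f_*$ gives a third track. Check 1 holds for every position of the beat. This proves (c).
\end{proof}

We call the states of $W$ {\bf work states}. We add two {\bf clock states}, $0$ and $1$, which delay the first track and copy the others:
\[
\delta\bigl(q,(b,z)\bigr)=\bigl(b,(q,z)\bigr)\qquad\text{for }q,b\in\{0,1\},\ z\in A'\times S_*.
\]
From now on, $(Q,A,\delta)$ is this enlarged transducer. If $q_1,\dots,q_m$ are clock states, the first track of $T_{q_1}\cdots T_{q_m}(x)$ begins with $q_1\cdots q_m$.

\section{The nested rays}

A {\bf labelling} of a layered map gives a letter of $A$ to each horizontal edge. To each vertical edge it gives either a blank or a pair $(\pm,q)$ with $q\in Q$. It must obey the following rules, where $a$ and $a'$ are the letters of the left and right edges of a vertex.
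\begin{itemize}
\item[(R1)] At a vertex with a stem, all spokes but the first are blank. If the stem is blank, the first spoke is blank and $a=a'$. If the stem is $(+,q)$, the first spoke is $(+,q')$ and $\delta(q,a')=(q',a)$. If the stem is $(-,q)$, the first spoke is $(-,q')$ and $\delta(q,a)=(q',a')$.
\item[(R2)] At a small vertex without a stem, $a=a'$, and the spokes are a blank followed by $(+,q)(-,q)$ for some work state $q$.
\item[(R3)] At a large vertex without a stem, $a=a'$, and the spokes are a blank followed by
\[
(+,0)^i\,(+,1)\,(+,0)^j\,(-,0)^j\,(-,1)\,(-,0)^i\qquad\text{for some }i,j\ge0.
\]
\end{itemize}
In (R3), the degree forces $i+1+j=m$.

So each non-blank spoke begins or continues a {\bf ray}, which follows first spokes downwards and along which the transducer runs. Rays are born in nested pairs, which are mirror images of each other. The two rays of a pair drift apart, and more and more younger pairs are born between them. The point is that nothing needs to be carried across these younger pairs: being deterministic, the two rays of a pair write the same word outwards.

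\subsection{The word of a face}

Let $\sigma$ be the map which deletes the first letter of a word.

\begin{lem}\label{words}
Given a labelling, one can attach a word $\xi_F\in A^\N$ to each face $F$ so that:
\begin{itemize}
\item[(a)] If $F'$ lies just below a horizontal edge of $F$, then $\xi_{F'}=\sigma\xi_F$.
\item[(b)] Let $F$ and $F'$ lie on the left and on the right of a vertical edge. Then $\xi_F=\xi_{F'}$, $\xi_F=T_q\xi_{F'}$ or $\xi_{F'}=T_q\xi_F$, according as the edge is blank, $(+,q)$ or $(-,q)$.
\end{itemize}
\end{lem}

\begin{proof}
Let the floor of $F$ be $v_0,\dots,v_s$, on $H_\ell$. Follow first spokes downwards from $v_0$ and from $v_s$. For $t\ge0$, these two paths bound a segment of $H_{\ell+t}$. Let $\lambda_t(F)$ and $\mu_t(F)$ be the letters of its first and last edges. By (R1), the relations in (b) hold with the word $\mu(F)$ in place of $\xi_F$ and $\lambda(F')$ in place of $\xi_{F'}$.

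We prove by induction on $t$ that $\lambda_t(F)=\mu_t(F)$ for all faces. For $t=0$, this holds because the inner vertices of a floor have no stem. Assume it for all indices less than $t$. Then every face has a well-defined word of length $t$, and these words satisfy (b).

Let $F_0,\dots,F_r$ be the faces between the first spokes of $v_0$ and $v_s$, from left to right. They are separated by the other spokes of $v_0$ and by all spokes of $v_1,\dots,v_{s-1}$. The labels of these spokes form a succession of blanks and of words
\[
(+,q_1)\cdots(+,q_p)(-,q_p)\cdots(-,q_1).
\]
The faces just before and just after such a word have the same word of length $t$, namely the image of the word of the central face under $T_{q_1}\cdots T_{q_p}$. So $F_0$, $F_r$ and all faces just below an edge of the floor of $F$ have the same word of length $t$. In particular,
\[
\lambda_t(F)=\lambda_{t-1}(F_0)=\mu_{t-1}(F_r)=\mu_t(F).
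\]

Put $\xi_F=\lambda(F)=\mu(F)$. Then (b) holds. So does (a), since $\xi_{F_0}=\sigma\xi_F$ and every face just below an edge of the floor has the same word as $F_0$.
\end{proof}

We also attach a {\bf depth} $(D_1,D_2)\in\Z^2$ to each face. It does not change across horizontal or blank edges. When we cross a ray of sign $\pm$ from left to right, $D_1$ changes by $\pm1$ if it is a clock ray, and $D_2$ changes by $\pm1$ if it is a work ray. These changes add up to zero around each vertex, so the depth is well defined up to an additive constant. It depends only on the positions, the signs and the kinds of the rays.

\subsection{What the rays compute}

\begin{lem}\label{rays}
Let $m=m(e)$. If some layered map has a labelling, then $M_e$ does not halt. If $M_e$ does not halt, then every layered map has a labelling.
\end{lem}

\begin{proof}
Consider a labelling and a face $F$. Its floor has a large inner vertex. By (R3) and lemma~\ref{words}, $\sigma\xi_F$ is an image under $T_{q_1}\cdots T_{q_m}$, where the $q_i$ are clock states and exactly one of them is $1$. So the first $m$ terms of the first track of $\sigma\xi_F$ contain exactly one $1$. Every $\sigma^t\xi_F$ is also the word of a face. Hence the first track of $\sigma\xi_F$ is an $m$-beat.

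The floor also has a small inner vertex. Let $F'$ be the face between its two non-blank spokes. Then $\sigma\xi_F=T_q\xi_{F'}$ for a work state $q$. Repeating this gives faces $F^0=F,F^1,F^2,\dots$, with floors on successive rows. Index the letters of their words by row numbers. Where both are defined, the word of $F^j$ is the output of $W$ on the word of $F^{j+1}$. So we have arbitrarily large rectangular pieces of an orbit of $W$, with an $m$-beat on the first track. By compactness there is a full such orbit, and $M_e$ does not halt by lemma~\ref{machine}(b).

Conversely, take the words $z^j$ of lemma~\ref{machine}(c), and let $u(\ell)=1$ exactly when $m$ divides $\ell$. In a layered map, start rays with the signs and kinds required by (R2) and (R3), and continue them along first spokes. Leave all other vertical edges blank. This defines the depth.

Give the letter $\bigl(u(\ell+D_1),z^{D_2}_\ell\bigr)$ to an edge of $H_\ell$ whose two faces have depth $(D_1,D_2)$. Now consider an edge of a ray from $H_{\ell-1}$ to $H_\ell$. If it separates the depths $(D_1,D_2)$ and $(D_1+1,D_2)$, give it the clock state $u(\ell+D_1)$. If it separates the depths $(D_1,D_2)$ and $(D_1,D_2+1)$, give it the state $q_\ell$ of a run of $W$ which takes $\bigl(u(\cdot+D_1),z^{D_2+1}\bigr)$ to $\bigl(u(\cdot+D_1),z^{D_2}\bigr)$. One such run is fixed for each $(D_1,D_2)$.

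Rule (R1) holds by construction. Two mirror spokes separate the same two depths, so they get the same state. The $m$ positive clock spokes of a vertex get $m$ consecutive terms of $u$. So (R2) and (R3) hold.
\end{proof}

\begin{lem}\label{rigid}
An automorphism $g$ of a layered map which preserves the orientation, the layering and a labelling is the identity.
\end{lem}

\begin{proof}
There is an integer $p$ with $gH_\ell=H_{\ell+p}$ for all $\ell$. By lemma~\ref{rows}, it is enough to rule out $p\ne0$.

Call {\bf germ} a sequence indexed by all large integers, up to a change of finitely many terms. By fact~\ref{kpfact}, the rule $x\mapsto\bigl(f_*(x_{\ell-1},x_\ell)\bigr)_\ell$ is an injective partial map $\Psi$ on germs. Let $\gamma_F$ be the germ of the third track of $\xi_F$, indexed by row numbers. By lemma~\ref{words}, adjacent faces with the same $D_2$ have the same germ. If $F,F'$ are adjacent and $D_2(F')=D_2(F)+1$, then $\gamma_F=\Psi\gamma_{F'}$. Any two faces are joined by a chain of adjacent faces, and $\Psi$ is injective. So $\gamma_F$ depends only on $j=D_2(F)$, and we write it $\gamma^j$.

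The faces $F^0,F^1,\dots$ of the previous proof show that $\gamma^j$ is defined for all large $j$, and $\gamma^j=\Psi\gamma^{j+1}$. The automorphism $g$ adds a constant $c$ to $D_2$, so $\gamma^{j+c}_{\ell+p}=\gamma^j_\ell$ for each large $j$ and all sufficiently large $\ell$. This gives arbitrarily large rectangular pieces of a diagram of $f_*$ with a common period. If $p\ne0$, a limit of them contradicts fact~\ref{kpfact}.
\end{proof}

\section{Implementing the rules with a single polygon}

Every edge of a map has one large end. The {\bf full label} of an edge says whether it is the left edge, the right edge, a spoke or the stem of that end. It also gives the label of the edge and, if the edge is horizontal, its bit. There are finitely many full labels, and they depend neither on $N$ nor on $k$. Rules (L1), (B), (R1), (R2) and (R3) are conditions on the full labels and the marks around a vertex. We call them the {\bf local rules}.

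\subsection{The large vertices}

There is a finite directed graph $G$, independent of $k$, in which each node $x$ has a full label and a vector $\wt(x)\in\Z^3$, with the following property. The full labels around a large vertex obey the local rules if and only if they can be read counterclockwise along a closed walk of $G$ whose nodes have total $\wt$ equal to $(1,0,0)$. We call such a walk {\bf correct}.

To build $G$, take one component for each allowed choice of the full labels of the left edge, the first spoke, the right edge and the stem, if there is one. With a stem, the component is a cycle
\[
\text{left},\ \text{first spoke},\ \text{blank},\ \text{right},\ \text{stem},
\]
with a loop at the third node. Without a stem, it is a cycle
\[
\text{left},\ \text{blank},\ (+,0),\ (+,1),\ (+,0),\ (-,0),\ (-,1),\ (-,0),\ \text{right}.
\]
The four nodes with state $0$ have loops, and further arcs allow any of them to be skipped. Their vectors are, in order, $(0,1,0)$, $(0,0,1)$, $(0,0,-1)$ and $(0,-1,0)$. Each left node has the vector $(1,0,0)$, and all other nodes have the zero vector. The first coordinate forces a correct walk to go round once. The other two force the equalities between the exponents in (R3).

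We now write a correct walk on the corners of the vertex, in such a way that one corner may carry anything. Denote the initial and terminal nodes of an arc $\alpha$ by $\alpha^-$ and $\alpha^+$. A {\bf type} is a triple $(\rho,\alpha,\beta)$, made of a {\bf rank} $\rho\in\Z/3\Z$ and two arcs of $G$, the {\bf own arc} $\alpha$ and the {\bf spare arc} $\beta$. Suppose that a corner of type $(\rho,\alpha,\beta)$ is followed counterclockwise by a corner of type $(\tilde\rho,\tilde\alpha,\tilde\beta)$. The {\bf reading} of the edge between them is the node
\[
\begin{array}{lll}
\alpha^+ &\text{if }\tilde\rho=\rho &\text{and }\alpha^+=\tilde\alpha^-,\\
\tilde\alpha^- &\text{if }\tilde\rho=\rho+1 &\text{and }\tilde\alpha^-=\tilde\beta^+,\\
\alpha^+ &\text{if }\tilde\rho=\rho-1 &\text{and }\alpha^+=\beta^-.
\end{array}
\]
In all other cases it is undefined. A family of $k$ types is {\bf balanced} if one of them has some rank $\rho$, the other $k-1$ have rank $\rho+1$ and a common spare arc $\beta$, and the own arcs $\alpha_1,\dots,\alpha_{k-1}$ of the latter satisfy
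\[
\wt(\beta^-)+\wt(\alpha_1^-)+\dots+\wt(\alpha_{k-1}^-)=(1,0,0).
\]

\begin{lem}\label{types}
\begin{itemize}
\item[(a)] If the types around a large vertex are balanced and all readings are defined, then the readings form a correct walk.
\item[(b)] Given a correct walk on the edges of a large vertex and any type on one corner, the other corners can be given types so that the family is balanced and the readings are this walk.
\item[(c)] There are a map $\omega$ from the types to some $\Z^s$ and a list of vectors, whose length does not depend on $k$, such that $k$ types are balanced if and only if the sum of their images is in the list.
\end{itemize}
\end{lem}

\begin{proof}
(a) The two readings on the sides of a corner of rank $\rho+1$ are the ends of its own arc. Those on the sides of the exceptional corner are the ends of $\beta$.

(b) Let $\rho$ be the given rank, and let $\beta$ be the arc by which the walk crosses the given corner. Give every other corner the type $(\rho+1,\alpha,\beta)$, where $\alpha$ is the arc by which the walk crosses it.

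(c) Take one copy of $\Z\times\Z^3$ for each pair $(\rho,\beta)$, and let $\omega(\rho,\alpha,\beta)$ be the vector $(1,\wt(\alpha^-))$ of that copy. For each type $t$, of rank $\rho$ say, and each arc $\beta$, put in the list the sum of $\omega(t)$ and of the vector $\bigl(k-1,\,(1,0,0)-\wt(\beta^-)\bigr)$ of the copy $(\rho+1,\beta)$. The first coordinates count the types in each copy, and the others give the required equation.
\end{proof}

\subsection{The cargos}

An angle sum can test that a sum of vectors vanishes. The next lemma turns this into a test that a sum belongs to a finite list. Again, one corner may carry anything.

\begin{lem}\label{cargo}
Let $d=5$ or $d\ge7$. Let $\Phi$ be a finite set, $\omega\colon\Phi\to\Z^s$ a map, and $\tau_1,\dots,\tau_r\in\Z^s$. Call {\bf cargos} the $6r$ symbols $\pm(i,j)$, with $1\le i\le r$ and $1\le j\le3$, together with a symbol $\emptyset$ if $d>5$. One can compute integer vectors $\Omega(\varphi,c)$, for $\varphi\in\Phi$ and $c$ a cargo, such that $\Omega(\varphi,c)$ determines $\omega(\varphi)$ and, for all $\varphi_1,\dots,\varphi_d\in\Phi$:
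\begin{itemize}
\item[(a)] If $\sum_\nu\Omega(\varphi_\nu,c_\nu)=0$ for some cargos $c_\nu$, then $\sum_\nu\omega(\varphi_\nu)$ is one of the $\tau_i$.
\item[(b)] If $\sum_\nu\omega(\varphi_\nu)$ is one of the $\tau_i$, there are cargos with $\sum_\nu\Omega(\varphi_\nu,c_\nu)=0$. We may prescribe any one cargo, or two opposite non-empty cargos.
\end{itemize}
\end{lem}

\begin{proof}
We work in $\Z^s\times\Z\times\Z\times\Z^{2r}$. Let $a_1,b_1,\dots,a_r,b_r$ be the basis of the last factor, and put
\[
\kappa_{i,1}=(0,0,0,a_i),\qquad\kappa_{i,2}=(0,0,0,b_i),\qquad\kappa_{i,3}=-(\tau_i,d,0,a_i+b_i),
\]
\[
\Omega(\varphi,\pm(i,j))=(\omega(\varphi),1,d-5,0)\pm\kappa_{i,j},\qquad
\Omega(\varphi,\emptyset)=(\omega(\varphi),1,-5,0).
\]
The last component determines the cargo, and then the first one determines $\omega(\varphi)$.

Suppose that the sum vanishes. By the third component, exactly five cargos are non-empty. By the last one, the number of cargos $(i,j)$ minus the number of cargos $-(i,j)$ is an integer $n_i$ which does not depend on $j$. Hence $3\sum|n_i|\le5$. By the second component, $\sum n_i=1$. So one $n_i$ is $1$ and the others are $0$. The first component now gives $\sum\omega(\varphi_\nu)=\tau_i$.

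For (b), use the cargos $(i,1)$, $(i,2)$, $(i,3)$, any two opposite non-empty cargos, and $d-5$ times $\emptyset$, in any order.
\end{proof}

\subsection{The letters}

Apply lemma~\ref{cargo}, with $d=k$, to the types and the list of lemma~\ref{types}(c). A {\bf large letter} is a type together with a cargo. Its {\bf weight} is the corresponding vector $\Omega$. The set of large letters does not depend on $k$, although their weights do.

The {\bf feature} of a small corner consists of a {\bf hue} $h\in\{0,1,2\}$, a {\bf slot} $j\in\Z/5\Z$, the information whether the corner is marked, and two types. These are the types of the two neighbouring corners of the same face. The first one is at the end of the {\bf first side} of the corner, and the second one at the end of its {\bf second side}. Here we cross the corner from its first side to its second side when we turn counterclockwise around the vertex.

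Take five features with a common hue and distinct slots. Arrange them around a small vertex so that the slot grows by one counterclockwise. For each of the five edges, they give the types on both sides of it at its large end. We call the five features {\bf admissible} if the five readings are defined, and if the full labels of these readings and the marks obey the local rules at the small vertex.

Apply lemma~\ref{cargo} again, with $d=5$. This time $\omega$ sends the features to distinct basis vectors, and the list consists of the sums over the admissible families. A {\bf small letter} consists of a hue, a slot, the information whether it is marked, and a cargo. A small letter and the two large letters next to it determine a feature and a cargo, and hence a {\bf weight} $\Omega$. We regard all weights, small and large, as vectors of one lattice.

We now choose a cyclic word $w$ of alternately small and large letters such that:
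\begin{itemize}
\item[(W1)] Exactly one letter of $w$ is marked.
\item[(W2)] Every alternating word of length four without a marked letter occurs in $w$.
\end{itemize}
Take a finite word with these properties, and append three long stretches of equal length whose small letters are unmarked and have the hues $0$, $1$ and $2$, respectively. Let $n=2N$ be the length of the result. The length of the stretches is fixed in the next proof, independently of $k$.

\subsection{The polygon}

\begin{lem}\label{polygon}
For each $k$, one can compute a convex $2N$-gon $P$, whose corners carry $w$ counterclockwise, with these properties.
\begin{itemize}
\item[(P1)] The first and second sides of a small corner of hue $h$ and slot $j$ have lengths $L_{h,j}$ and $L_{h,j+1}$. For each $h$, the five numbers $L_{h,j}$ are distinct.
\item[(P2)] A family of corners of $P$, with repetitions allowed, never has angle sum $\pi$. It has angle sum $2\pi$ if and only if it consists of $5$ small corners or of $k$ large corners, and has total weight zero.
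\item[(P3)] $P$ has no symmetry other than the identity.
\end{itemize}
Its angles are rational multiples of $\pi$, and its vertices have algebraic coordinates.
\end{lem}

\begin{proof}
{\it The angles.} Choose an integer linear form $\theta$ which vanishes on no non-zero vector that is a sum of at most $2k$ weights or a difference of two weights. For a small rational $\varepsilon>0$, give a corner of weight $\Omega$ the angle
\[
\frac{2\pi}5+2\pi\varepsilon\,\theta(\Omega)\quad\text{if it is small},\qquad
\frac{2\pi}k+2\pi\varepsilon\,\theta(\Omega)\quad\text{if it is large}.
\]
We take $\varepsilon$ so small that $2\pi\varepsilon|\theta(\Omega)|<\pi/(10k^2)$ for all weights. Then all angles lie between $\pi/k$ and $\pi$. A family with angle sum at most $2\pi$ has fewer than $2k$ members, so its total perturbation is less than $\pi/(5k)$ in absolute value.

If the family has $x$ small and $y$ large corners, its unperturbed sum is $2(kx+5y)\cdot\pi/(5k)$. As $5k$ is odd, the sum cannot be $\pi$. It is $2\pi$ exactly when $kx+5y=5k$ and the total weight is zero. As $k$ is prime to $5$, the equation means that $(x,y)$ is $(5,0)$ or $(0,k)$. This proves (P2).

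The marked corner has a feature of its own, so no other small corner has its weight. Hence no other corner has its angle. Its two sides have different lengths by (P1), and (P3) follows.

{\it The sides.} Each side has exactly one small end, whose hue we call the hue of the side. So (P1) assigns one length to each side. We must choose the lengths so that the polygon closes up.

Let $P_0$ be the union of $2N$ congruent triangles with angles $\pi/N$, $\pi/5$ and $\pi/k$, placed around a centre $O$ by successive reflections. It is a convex polygon with the unperturbed angles. All its sides have the same length $L$ and lie at the same distance $R>0$ from $O$.

We look for lengths $L_{h,j}=L_h+j\eta$, for $j=0,\dots,4$, with $\eta>0$. Carry a frame along a path with the prescribed lengths and angles. The initial and final frames differ by a direct isometry $\Gamma(\varepsilon,\eta,L_0,L_1,L_2)$, which depends smoothly on the parameters. The path closes up with the right angles if and only if $\Gamma$ is the identity. This is the case at $(0,0,L,L,L)$.

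At that point, the derivative of $\Gamma$ with respect to the length of one side is the infinitesimal translation along that side of $P_0$. Put $O=(0,0,1)$, and identify the Lie algebra of the isometry group with Minkowski space in the usual way. Up to a common sign, this translation is the unit normal
\[
(\cosh R\cos\psi,\ \cosh R\sin\psi,\ \sinh R)
\]
of the side, where $\psi$ is the polar angle of the foot of the perpendicular from $O$. So $\partial\Gamma/\partial L_h$ is a non-zero multiple of $(\zeta_h\cosh R,\ \sinh R)\in\mathbb C\times\mathbb R$, where $\zeta_h$ is the mean of $e^{i\psi}$ over the sides of hue $h$. The three derivatives are independent if $\zeta_0,\zeta_1,\zeta_2$ are not collinear.

The triangles have acute angles, so each foot lies on its side, in a sector of width $\pi/N$ which does not depend on $k$. When the three stretches of $w$ become long, the points $\zeta_h$ therefore tend, uniformly in $k$, to the centres of mass of three thirds of the unit circle. These are not collinear. We fix the stretches so that the $\zeta_h$ are not collinear for any $k$.

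By the implicit function theorem, for all small $\varepsilon$ and $\eta$ there are $L_0,L_1,L_2$ near $L$ for which the path closes up. The resulting polygon is close to $P_0$, so it is convex.

{\it The computation.} For rational $\varepsilon$, the existence of a convex polygon with the prescribed angles and with (P1) is a first-order statement about the coordinates of its vertices, with algebraic coefficients. By Tarski's theorem \cite{tarski}, we can decide it and, if it holds, find an algebraic solution. We try $\varepsilon=1/t$ for larger and larger integers $t$ until we succeed.
\end{proof}

\section{Completing the proof}

Given $M_e$, let $m=m(e)$ and $k=2m+3$, and let $P$ be the polygon of lemma~\ref{polygon}. Its number of sides does not depend on $e$.

\subsection{From a tiling to a labelling}

Consider a tiling by $P$. It is locally finite, since the tiles are congruent and compact. By (P3), each tile carries the letters of $w$ in a well-defined way.

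If a corner of a tile lay inside a side of another tile, the corners at this point would have angle sum $\pi$. This is excluded by (P2), so the tiling is edge-to-edge. By (P2) again, it is a map, and the total weight at each vertex is zero.

Take a small vertex. By lemma~\ref{cargo}(a), its five features form an admissible family. In particular, they have a common hue $h$. By (P1), each edge at the vertex has length $L_{h,j}$ for a unique $j\in\Z/5\Z$. Going counterclockwise, $j$ grows by one across a direct copy of $P$ and drops by one across a mirror copy. Five steps $\pm1$ add up to a multiple of $5$ only if they are all equal. So the five tiles have the same handedness. Every edge has a small end, so all tiles have the same handedness. After a reflection, we may assume that they are all direct.

The slots now grow counterclockwise around each small vertex. By admissibility, all readings are defined, and their full labels obey the local rules at the small vertices. At a large vertex, the types are balanced by lemmas~\ref{cargo}(a) and~\ref{types}(c). So the local rules hold there too, by lemma~\ref{types}(a). By (W1) and lemma~\ref{marks}, the map is layered, and we have a labelling of it. By lemma~\ref{rays}, $M_e$ does not halt.

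A symmetry of the tiling preserves the letters, by (P3). It preserves the orientation, since all tiles have the same handedness. So it preserves the layering and the labelling. By lemma~\ref{rigid}, it fixes every vertex, and hence it is the identity. This proves (ii) and one half of (i).

\subsection{From a labelling to a tiling}

Suppose that $M_e$ does not halt. By lemmas~\ref{rows} and~\ref{rays}, there is a layered map with a labelling. We shall write $w$ counterclockwise around each face, with the small letters at the small vertices, so that:
\begin{itemize}
\item[($*$)] At each vertex, the total weight is zero. At each small vertex, the hue is constant and the slot grows by one counterclockwise.
\end{itemize}
This is enough. Indeed, replace each face by a copy of $P$. By (P1), the two copies of each edge have the same length. By (P2), the angles at each vertex add up to $2\pi$. We obtain a complete, simply connected surface of curvature $-1$, that is, the hyperbolic plane, tiled by direct copies of $P$.

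We begin with the vertices which have a stem. At a large one, rule (B) fixes the bits, so all full labels are known. We choose a correct walk which reads them. By lemmas~\ref{types} and~\ref{cargo}(b), we can give letters to all $k$ corners, with this walk as readings and with total weight zero. At a small one, we give letters to the two upper corners only. They are unmarked, and have the same hue, consecutive slots in counterclockwise order, and opposite cargos. So both ends of every floor now carry unmarked letters.

Next we go down row by row. Suppose that $w$ has been written on all faces whose floor is on $H_\ell$, in agreement with the letters already chosen, and with each mark at an inner vertex of the floor. This fixes the bits on $H_\ell$, as explained after lemma~\ref{marks}. We perform three steps.
\begin{enumerate}
\item Take a large vertex of $H_\ell$ without a stem. Its upper corner already has a letter, over which we have no control. Choose a correct walk which reads the full labels. By lemmas~\ref{types} and~\ref{cargo}(b), we can give letters to the other corners, with this walk as readings and with total weight zero.

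\item Take a small vertex of $H_\ell$. Leave its lower corners unmarked, and give them the hue and the slots required by ($*$). Each neighbour of this vertex is large, and lies on $H_{\ell-1}$, lies on $H_\ell$, or has a stem. So all corners of the neighbours have letters. The five features are therefore known, and the readings give the true full labels of the five edges. Hence the features are admissible. Either one cargo or two opposite cargos are already chosen. By lemma~\ref{cargo}(b), we can choose the others so that the total weight is zero.

\item Take a face whose floor is on $H_{\ell+1}$. It has received unmarked letters at three or four consecutive corners: the two ends of its floor and its one or two corners on $H_\ell$. By (W2), we can write $w$ around it in agreement with them. Its mark then falls at an inner vertex of its floor.
\end{enumerate}

To start at a given row $H_{\ell_0}$, perform step 1 there, using the bit $0$ and an arbitrary upper letter at each large vertex without a stem. Give arbitrary unmarked letters to the lower corners of the small vertices of this row, and perform step 3. The induction then gives ($*$) at all vertices below $H_{\ell_0}$.

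There are finitely many ways to write $w$ around a face, and condition ($*$) at a vertex involves only the faces around it. Letting $\ell_0$ tend to $-\infty$, we get ($*$) everywhere by compactness. Theorem~\ref{main} is proved.

\section{A few corollaries}

Goodman-Strauss \cite{gsap} constructed a {\bf strongly aperiodic} set of tiles of the hyperbolic plane: it admits tilings, none of which has a symmetry of infinite order. Applying theorem~\ref{main} to a machine which never halts, we see that one tile is enough.

\begin{thm}
There is a convex polygon, whose angles are rational multiples of $\pi$, which tiles the hyperbolic plane and all of whose tilings have a trivial symmetry group.
\end{thm}

In the next two statements, $n$ is the integer of theorem~\ref{main}, and polygons have algebraic vertices.

\begin{thm}\label{complete}
The set of convex $n$-gons which tile the hyperbolic plane is $\Pi^0_1$-complete.
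\end{thm}

\begin{proof}
Hardness is theorem~\ref{main}. By the usual compactness argument, see \cite[Theorem 3.8.1]{gs}, a polygon tiles if and only if non-overlapping copies of it cover arbitrarily large discs. For a given disc, areas give a computable bound on the number of copies which meet it. So Tarski's theorem decides whether that disc can be covered.
\end{proof}

A {\bf corona} of a patch is a family of further tiles which touch the patch and surround it completely, without overlaps. The {\bf Heesch number} of a tile is the largest number of successive coronas which can be built around it. It is finite if the tile does not tile the plane, see \cite{gssurvey}. The next result strengthens the unboundedness proved in \cite{maiti}, since the number of sides is now fixed.

\begin{thm}
No computable function of the polygon bounds the finite Heesch numbers of the convex $n$-gons of the hyperbolic plane. In particular, these numbers are unbounded.
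\end{thm}

\begin{proof}
If copies of $P$ cover a disc of radius $(h+2)\operatorname{diam}P$ without overlaps, a copy containing the centre has $h$ coronas. With a computable bound, we could therefore decide whether $P$ tiles by testing a single disc, as in the proof of theorem~\ref{complete}.
\end{proof}

\section{Conclusion}

The number of tiles in theorem~\ref{main} is optimal, but the number of sides is enormous, and we have not tried to estimate it. The least $n$ for which the problem is undecidable remains unknown. Our method also says nothing about the homogeneous tilings of \cite{maiti}. In their duals, all angles at a vertex are equal, whereas our code lies in the small differences between these angles.

Finally, the proof does not transfer to the Euclidean plane. It needs an order of construction in which each new tile is constrained at only four of its many corners, all the other corners being left to later tiles. This is possible because the rows grow exponentially.

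\end{document}
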